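# Every closed symplectic manifold has infinite Hofer diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hamiltonian diffeomorphism group of every closed symplectic manifold of positive dimension has infinite diameter in Hofer's metric, and contains quasi-flats of every finite rank. The proof rests on an approximation theorem: in dimension at least four, the spectral metrics over fields of different characteristics are independent. It also shows that the spectral norm over $\mathbb Z$ is unbounded in these dimensions.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, $n\ge1$. The Hofer norm of $\phi\in\mathrm{Ham}(M)$ is
$$\|\phi\|=\inf\int_0^1(\max H_t-\min H_t)\,dt,$$
where the infimum is over Hamiltonians $H$ with time-one map $\phi$.

McDuff and Slimowitz [MSl] divide its computation into two problems: minimizing length within a homotopy class of paths, and minimizing over all classes. They solve the first for slow autonomous flows, and observe that the second is hard unless $\pi_1\mathrm{Ham}(M)$ is known. The same difficulty underlies the conjecture that $\mathrm{Ham}(M)$ always has infinite diameter [MS1, Problem 20]. The universal cover has infinite diameter ([Os], see also [McD]), but Hamiltonian loops might provide short cuts.

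**Previous results.** The conjecture was known for surfaces [LM, Po], for symplectically aspherical manifolds [Sc, Os], for $\mathbb{CP}^n$ [EP1], and under various hypotheses on quantum homology [McD]. Quasi-flats of every rank, and in many cases of infinite rank, were known:

- in the presence of suitable Lagrangians or aperiodic flows [Py, Us], which covers surfaces of positive genus;
- for $S^2$ [CHS, PS];
- for a class of monotone manifolds that includes $\mathbb{CP}^n$ and many Fano complete intersections [JK].

Kawamoto and Shelukhin [KS] discovered that the spectral norm over $\mathbb Z$ is unbounded on $\mathbb{CP}^n$ for $n\ge2$, although it is bounded over each field. Jo and Kang [JK] record the diameter conjecture as open, and suggest the stronger conjecture that the spectral norm over $\mathbb Z$ is always unbounded.

**Notation.** Let $\widehat{\mathcal H}\cong\widetilde{\mathrm{Ham}}(M)\times\mathbb R$ be the group of classes $[H]$ of Hamiltonians. Two Hamiltonians are identified if their isotopies are homotopic rel endpoints and their integrals over $[0,1]\times M$ agree. Constant Hamiltonians $[a]$ are central, and $[0]$ is the identity. Let $c^M_R$ be the spectral invariant of the unit, with coefficients in a ring $R$. For a field $\mathbb F$,
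$$d^M_{\mathbb F}(g,h)=\max\{c^M_{\mathbb F}(gh^{-1}),\,c^M_{\mathbb F}(hg^{-1})\}$$
is a bi-invariant pseudometric on $\widehat{\mathcal H}$. The spectral norm $\gamma_R(\phi)$ is the infimum of $c^M_R(g)+c^M_R(g^{-1})$ over all $g$ with time-one map $\phi$. One has $\gamma_{\mathbb F}\le\gamma_{\mathbb Z}\le\|\cdot\|$.

**Theorem A.** *Let $\dim M\ge4$ and $k\ge1$. There are $\psi_1,\dots,\psi_k\in\mathrm{Ham}(M)$ and $C>0$ such that the maps $\psi^v=\psi_1^{v_1}\cdots\psi_k^{v_k}$ satisfy, for all $v,w\in\mathbb Z^k$,*
$$\tfrac12|v-w|_\infty\le\gamma_{\mathbb Z}\big(\psi^v(\psi^w)^{-1}\big)\le\|\psi^v(\psi^w)^{-1}\|\le C|v-w|_\infty .$$

Together with the known results for surfaces, this shows that **for every closed symplectic manifold of positive dimension, $\mathrm{Ham}(M)$ has infinite Hofer diameter and contains a quasi-isometric copy of $\mathbb R^k$ for every $k$.** It also proves the conjecture of [JK] in dimension at least four.

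The main step is an analogue of weak approximation for valuations.

**Theorem B.** *Let $\dim M\ge4$. Given distinct primes $\ell_1,\dots,\ell_k$, elements $g_0,\dots,g_k\in\widehat{\mathcal H}$ and $\varepsilon>0$, there is $g\in\widehat{\mathcal H}$ such that $d^M_{\mathbb F}(g,g_i)<\varepsilon$ whenever $\operatorname{char}\mathbb F=\ell_i$, and $d^M_{\mathbb F}(g,g_0)<\varepsilon$ for every other field $\mathbb F$.*

**Corollary C.** *(a) If $\dim M\ge4$, there is a sequence in $\mathrm{Ham}(M)$ whose Hofer norms tend to infinity and whose spectral norms tend to zero uniformly over all fields.*

*(b) For $n\ge2$, the space of Hofer–Lipschitz homogeneous quasimorphisms on $\mathrm{Ham}(\mathbb{CP}^n)$ is infinite-dimensional.*

Two independent quasimorphisms as in (b) were found in [KS].

**Foundations.** The results we quote are stated in §2 and §6.1. For semipositive $M$ they are classical. For general $M$ we use the integral Floer theory constructed in the preprints of Bai and Xu [BX1, BX2].

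**Outline.** In §3 we construct a compactly supported Hamiltonian diffeomorphism of $\mathbb R^{2n}$, $n\ge2$, for which a min–max value $m_{\mathbb F}$ between two transverse Lagrangian planes depends on the characteristic. In §§4–5 we place a copy of this map at each intersection point of two fine Lagrangian grids. After a correction supported off the grids, the result approximates, over each field $\mathbb F$, the flow of $m_{\mathbb F}\chi$ for a prescribed function $\chi$. This gives Theorem B.

Theorem B produces elements that shift all spectral invariants by different amounts over different fields. In §6 we show that a loop cannot do this, because the determinant of an invertible integral Novikov matrix has the same valuation in every characteristic. So loops provide no short cuts to these elements.

The comparison of characteristics follows [KS]. That min–max values of functions can depend on the field is known; see [We]. The construction was also motivated by prime localization [LS] and by symplectic homogenization [V3].

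## 2. Generating functions

On $\mathbb R^{2n}=\mathbb C^n$ we use $\omega=\sum dq_i\wedge dp_i$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$, the flow is $\phi_H^t$, and $\phi_H=\phi_H^1$. Let $\mathcal G$ be the group of time-one maps of compactly supported Hamiltonians on $\mathbb R^{2n}$. Put
$$L=\{p=0\},\qquad L'=\{q=0\}.$$

Let $X$ be a closed connected oriented manifold. A *generating function* is a function $S(x;\zeta)$ on $X\times\mathbb R^k$ such that $\partial_\zeta S$ is transverse to zero, and $S$ differs from a nondegenerate quadratic form in $\zeta$ by a $C^1$-bounded function. It generates the Lagrangian $\{(x,\partial_xS):\partial_\zeta S=0\}$.

Write $S^{\le t}$ for the sublevel sets, and $S^{-\infty}$ for a very negative one. If the quadratic form has index $i$, then
$$H_{*+i}(X\times\mathbb R^k,S^{-\infty};\mathbb F)\cong H_*(X;\mathbb F).$$
Let $c_-(S)$, respectively $c_+(S)$, be the infimum of those $t$ for which $S^{\le t}$ carries the point class, respectively the fundamental class. Duality over a field gives $c_+(-S)=-c_-(S)$. If $X$ is a point, we call $c_-=c_+$ the *min–max value* of $S$.

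Every Lagrangian Hamiltonian isotopic to the zero section has a generating function [Si]. It is unique up to stabilization, fibrewise diffeomorphism and addition of a constant [V1, Th].

Let $\phi\in\mathcal G$, and write $\phi(q,p)=(Q,P)$. The covectors
$$(P-p)\,dQ+(q-Q)\,dp\quad\text{at the points }(Q,p)$$
form a Lagrangian in $T^*\mathbb R^{2n}$ that equals the zero section outside a compact set. Compactify the base to the sphere $\mathbb S^{2n}$. Let $S_\phi(Q,p;\zeta)$ be a generating function for this Lagrangian, with critical value $0$ at infinity. Viterbo's invariant $c_{\mathbb F}(\phi)=c_+(S_\phi)$ has the following properties over every field ([V1]; see also [HLS, §5.1]).

- **(V1)** We have $c_{\mathbb F}\ge0$, $\;c_{\mathbb F}(\phi^{-1})=-c_-(S_\phi)$, and $c_{\mathbb F}(\phi\psi)\le c_{\mathbb F}(\phi)+c_{\mathbb F}(\psi)$.
- **(V2)** The invariant is unchanged under conjugation by $\mathcal G$ or by affine unitary maps. Replacing $H$ by $H^{[s]}=sH(\cdot/\sqrt s)$ multiplies $c_{\mathbb F}(\phi_H)$ by $s$.
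- **(V3)** The number $c_{\mathbb F}(\phi_H)$ is at most $\int_0^1\max H_t\,dt$. It is also at most the displacement energy of the support of $H$.

We also use the filtered isomorphism between Floer homology and generating function homology [V2, MO, Mi], in the following form.

- **(V4)** The invariant $c_{\mathbb F}$ equals the Floer-theoretic spectral invariant. That is, for small $\eta>0$ the Floer homology over $\mathbb F$ of a small nondegenerate perturbation of $H-\eta|z|^2$ is one-dimensional. The least action level of a cycle representing its generator tends to $c_{\mathbb F}(\phi_H)$ as $\eta$ and the perturbation tend to zero.

With a field fixed, write $\phi\preceq_a\psi$ if $c_{\mathbb F}(\phi\psi^{-1})\le a$, and abbreviate $\preceq_0$ to $\preceq$. By (V1) and (V2), such relations can be chained and multiplied, and the errors add. By (V3),
$$H\le H'+a\quad\Longrightarrow\quad\phi_H\preceq_a\phi_{H'}.\tag{2.1}$$
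Define $d_{\mathbb F}$ on $\mathcal G$ by the same formula as $d^M_{\mathbb F}$. Finally, put
$$m_{\mathbb F}(\phi)=\text{the min–max value of }S_\phi(0,0;\cdot)\text{ over }\mathbb F .$$
The restriction of $S_\phi$ to $\{p=0\}\cup\{\infty\}=\mathbb S^n$ generates $\phi(L)$. By uniqueness, $m_{\mathbb F}(\phi)$ can be computed from the fibre over $0$ of any generating function for $\phi(L)$ with critical value $0$ at infinity.

## 3. A min–max value that depends on the characteristic

**Proposition 3.1.** *Let $n\ge2$ and let $\ell$ be prime. There are $\phi\in\mathcal G$ and numbers $m_0<m_1$ such that $m_{\mathbb F}(\phi)=m_1$ if $\operatorname{char}\mathbb F=\ell$, and $m_{\mathbb F}(\phi)=m_0$ otherwise.*

*Proof.* **Step 1: two functions on $\mathbb R^n$.** Choose a compact embedded arc $D_1$ and a compact embedded $(n-1)$-disc $D_2$ in $\mathbb R^n$ that meet transversally in exactly $\ell$ interior points, all of the same sign. To do so, let the arc spiral around the edge of the disc. This is where $n\ge2$ is needed.

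Near each $D_j$ choose tubular coordinates $(s,\nu)$ in which $D_j=\{|s|\le1,\ \nu=0\}$. Consider the function $|\nu|^2-\lambda(|s|)$, where $\lambda$ is smooth, vanishes on $[0,1]$, and has positive derivative on $(1,\infty)$. Call this function $g$ near $D_1$ and $h$ near $D_2$. At each point of $D_1\cap D_2$, the sum $g+h$ has a nondegenerate minimum with value $0$.

Choose a smooth function $u$ on $\mathbb R^n$ that equals $g+h$ near $D_1\cap D_2$, is positive off $D_1\cap D_2$, and equals $2|x|^2$ near infinity. Extend $g$ to $\mathbb R^n$ so that it equals $u-h$ near $D_2$ and $|x|^2$ near infinity. Extend $h$ as $u-g$.

Now perturb $g$ on a compact set disjoint from $D_1$, and $h$ on a compact set disjoint from $D_2$. Since $u>0$ on these sets, small generic perturbations give the following properties.

- We have $g+h\ge0$.
- The function $F(x,y)=g(x)+h(y)$ has finitely many critical values.
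- The critical set of $F$ at level $0$ is exactly $D_1\times D_2$.

Choose $\tau>0$ so that $0$ is the only critical value of $F$ in $[-2\tau,2\tau]$. For $0<a,b\le\tau$, the group $H_n(F^{\le b},F^{\le-a};\mathbb F)$ is generated by a slight enlargement of the disc $D_1\times D_2$, with its boundary pushed down by the gradient flow. Indeed, subtract a small multiple of $|s|^2$ from $g$ and $h$ near $D_1$ and $D_2$. This replaces $D_1\times D_2$ by a single nondegenerate critical point, with this descending disc.

Put $v(x,y)=y-x$. Since $g+h\ge0$, we have $v\ne0$ wherever $F<0$. The degree of $v$ on the disc is $\pm D_1\cdot D_2=\pm\ell$. Hence
$$v_*:H_n(F^{\le b},F^{\le-a};\mathbb F)\to H_n(\mathbb R^n,\mathbb R^n\setminus0;\mathbb F)=\mathbb F\quad\text{has image }\ell\,\mathbb F.\tag{3.1}$$

**Step 2: a function on $\mathbb R^{3n}$.** Let $e:\mathbb R^n\to[0,\tau]$ be smooth, with $e(0)=\tau$ and compact support in $\{|\xi|<r\}$. The number $r\le1$ is chosen below. Put
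$$S_0(x,y,\xi)=F(x,y)+\xi\cdot v,\qquad S=S_0-e(\xi).$$
Both are $C^1$-bounded perturbations of the nondegenerate quadratic form $\mathcal Q=|x|^2+|y|^2+\xi\cdot v$, which has index $n$. The map $v$ is an isomorphism on the maximal negative subspace $\{x=-y,\ \xi=-v\}$. Therefore the degree of $v$ identifies $H_n(\mathbb R^{3n},S^{-\infty};\mathbb F)$ with $\mathbb F$.

On $\{v=0\}$ we have $S_0\ge0$ and $S\ge-\tau$. So the min–max value of $S$ is at least $-\tau$. Also, all critical points of $S_0$ lie in $\{v=0\}$, so $S_0$ has no negative critical value.

Suppose $\operatorname{char}\mathbb F\ne\ell$, and let $-\tau<t<0$. By (3.1) there is a cycle of $(F^{\le t+\tau},F^{\le t})$ of nonzero degree. Placed in $\{\xi=0\}$, it lies in $S^{\le t}$ and its boundary lies in $S_0^{\le t}$. The negative gradient flow of $S_0$ pushes this boundary into $S^{-\infty}$ inside $S_0^{\le t}\subset S^{\le t}$, without meeting $\{v=0\}$. We obtain a cycle of $(S^{\le t},S^{-\infty})$ of nonzero degree. So the min–max value is $m_0=-\tau$.

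Suppose $\operatorname{char}\mathbb F=\ell$, and let $t=-\tau/2$. The degree map on $H_n(S^{\le t},S^{-\infty})$ factors through $H_n(S^{\le t},S_0^{\le t})$. By excision, we may intersect the latter pair with $\{|\xi|\le r\}$. There $(x,y)$ stays in a compact set independent of $r$, so we can choose $r$ such that $|\xi\cdot v|\le\tau/4$ there. Projection to $(x,y)$ then maps the pair into $(F^{\le3\tau/4},F^{\le-\tau/4})$. By (3.1) the degree map vanishes. So the min–max value is a number $m_1\ge-\tau/2$, the same for all fields of characteristic $\ell$.

**Step 3: realization by a Hamiltonian diffeomorphism.** For $q\in\mathbb R^n$ put
$$\Sigma(q;x,y,\xi)=S(x,y,\xi)-q\cdot y+|q|^2/8 .$$
The fibrewise critical locus and the generated covector $p$ are given by
$$\xi=\nabla g(x),\qquad y=x+\nabla e(\xi),\qquad q=\xi+\nabla h(y),\qquad p=q/4-y .$$
The locus is cut out transversally and is parametrized by $x$. From $(q,p)$ one recovers $y$, then $\xi$, then $x$. So $\Sigma$ generates an *embedded* Lagrangian plane. For large $|x|$ we have $(q,p)=(4x,0)$ and $\Sigma=0$.

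The same holds along the linear path from $(|x|^2,|y|^2,0)$ to $(g,h,e)$. This gives a compactly supported isotopy of embedded Lagrangians starting at $L$. Since $H^1_c(\mathbb R^n)=0$, it extends to a compactly supported Hamiltonian isotopy. Thus $\Sigma$ generates $\phi(L)$ for some $\phi\in\mathcal G$.

In the variables $\zeta=(x-q/4,\ y-q/4,\ \xi-q/2)$ we have $\Sigma=\mathcal Q(\zeta)+\Sigma_1(q,\zeta)$, where $\Sigma_1$ is $C^1$-bounded. For $0\le s\le1$, the fibrewise critical points of $\mathcal Q+s\Sigma_1$ lie in a fixed ball. On that ball $\Sigma_1(q,\cdot)$ vanishes once $|q|$ is large. So we can cut off $\Sigma_1$ at large $|q|$ without changing the Lagrangian. The result is a generating function for $\phi(L)$ over $\mathbb S^n$, with critical value $0$ at infinity, whose fibre over $0$ is $S$. ∎

## 4. A local comparison

The next lemma converts the single number $m_{\mathbb F}(\phi)$ into inequalities in $\mathcal G$. These inequalities have no error term, which will allow us to multiply arbitrarily many of them.

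Call a pair $(A,E)$ of compactly supported time-dependent Hamiltonians on $\mathbb R^{2n}$ a *model of height $a$* if

- $A_t=a$ near the origin;
- $\phi_A^t(L)\cap L'=\{0\}$ for $0\le t\le1$;
- $E_t=0$ near $L$.

The neighbourhoods are required to be independent of $t$.

**Lemma 4.1.** *Let $\phi\in\mathcal G$, $m\in\mathbb R$ and $\varepsilon>0$. There are models $(A^\pm,E^\pm)$ of heights $m\pm\varepsilon$ such that*
$$\phi_{A^-}\phi_{E^-}\preceq\phi\preceq\phi_{A^+}\phi_{E^+}$$
*over every field $\mathbb F$ with $m_{\mathbb F}(\phi)=m$.*

*Proof.* We first prove the lower bound. Put $a=m-\varepsilon$, $S=S_\phi$, and $D_r=\{|Q|\le r,\ |p|\le r\}$. Choose constants as follows.

- Choose $r$ so that the Lagrangian of $\phi$ is the zero section outside $D_r$. Over those points the only fibrewise critical value of $S$ is $0$.
- Choose $C\ge|a|$ bounding the absolute values of all fibrewise critical values of $S$.
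- Choose $\rho<r/2$ so that $|S(z;\zeta)-S(0;\zeta)|\le\varepsilon$ for all $z\in D_{2\rho}$ and all $\zeta$.

Let $\beta:\mathbb R^n\to[0,1]$ be a cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. For constants $R'\gg R\gg r$, define
$$w_1(Q,p)=\kappa(Q)\beta(p/R),\qquad w_2(Q,p)=\kappa'(p)\beta(Q/R').$$
Here $\kappa,\kappa'\in C_c^\infty(\mathbb R^n)$ are chosen, in the order $\kappa,R,\kappa',R'$, so that

- $\kappa=-a$ near $0$, $\;\kappa\ge-a$ for $|Q|\le\rho$, $\;\kappa=C$ for $\rho\le|Q|\le r$, and $\kappa\ge0$ for $|Q|\ge r$;
- $\kappa'\ge0$, $\;\kappa'=0$ near $0$, and $\kappa'=2C$ for $\rho\le|p|\le2R$.

For large $R$ and $R'$ the mixed derivatives $\partial_Q\partial_pw_j$ are small. The equations
$$P=p+t\,\partial_Qw_j(Q,p),\qquad q=Q+t\,\partial_pw_j(Q,p)$$
therefore define isotopies $\sigma_j^t\in\mathcal G$. By the Hamilton–Jacobi equation, $(\sigma_j^t)^{-1}$ is generated by the Hamiltonian whose value at $(q,p)$ is $-w_j(Q,p)$. Call this Hamiltonian $A$ for $j=1$ and $E$ for $j=2$.

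The function $E$ vanishes near $L$. On $\{|p|<R\}$ we have $A=-\kappa(q)$. So for $R>\max|\nabla\kappa|$, the Lagrangian $\phi_A^t(L)$ is the graph of $-t\nabla\kappa$. Thus $(A,E)$ is a model of height $a$.

We claim that $\widetilde S=S+w_1+w_2$ is a generating function for $\sigma_1^1\phi\,\sigma_2^1$. At points with $|p|\le R/2$, composing $\phi$ with $\sigma_1^1$ just adds $\nabla\kappa(Q)$ to $P$. At points with $|p|\ge R/2$, the map $\phi$ is the identity. In both cases the Lagrangian of $\sigma_1^1\phi$ is that of $\phi$ translated by $dw_1$. The same argument, with the cases $|Q|\le R'/2$ and $|Q|\ge R'/2$, applies to precomposition with $\sigma_2^1$. This proves the claim.

By construction, $w_1+w_2\ge C$ on $D_r\setminus\operatorname{int}D_\rho$, and $w_1+w_2\ge0$ outside $D_r$. So all fibrewise critical values of $\widetilde S$ over the complement of $\operatorname{int}D_\rho$ are nonnegative.

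Let $t<0$. The fibrewise negative gradient flow pushes the part of $\widetilde S^{\le t}$ over that complement into $\widetilde S^{-\infty}$. Every relative cycle in $\widetilde S^{\le t}$ is therefore homologous to one lying over $D_{2\rho}$. Over $D_{2\rho}$ we have $w_1+w_2\ge-a$, and hence
$$\widetilde S(z;\zeta)\ge S(0;\zeta)-\varepsilon-a=S(0;\zeta)-m .$$
So the cycle lies in $D_{2\rho}\times\{S(0;\cdot)\le m+t\}$. Since $m+t<m_{\mathbb F}(\phi)$, it cannot represent the point class. Thus $c_-(\widetilde S)\ge0$. By (V1) this says $\mathrm{id}\preceq\sigma_1^1\phi\,\sigma_2^1$, which is equivalent to $\phi_A\phi_E\preceq\phi$.

For the upper bound take $a=m+\varepsilon$. In the conditions on $\kappa$ and $\kappa'$, replace $C$ by $-C$ and turn the lower bounds on these functions into upper bounds. The min–max value of $-S(0;\cdot)$ is $-m$, so the same argument gives $c_-(-\widetilde S)\ge0$. Hence $c_+(\widetilde S)\le0$. ∎

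## 5. From one min–max value to a flow

Let $\Gamma\subset\mathbb C$ be the square grid $\{q\in R\mathbb Z\}\cup\{p\in R\mathbb Z\}$, and let $\Gamma'=\Gamma+R(1+i)/2$. Put
$$K=\Gamma^n,\qquad K'=(\Gamma')^n,\qquad Z=K\cap K'.$$
Below, *periodic* means invariant under the lattice $R\mathbb Z^{2n}$.

The balls of radius $R/4$ about the points of $Z$ are disjoint. For each $z\in Z$, an affine unitary map $j_z$ with $j_z(0)=z$ identifies $(L,L')$ with $(K,K')$ inside the ball about $z$. We choose the maps $j_z$ periodically.

The following lemma is the commuting-cover argument of [EP2].

**Lemma 5.1.** *If $H$ has compact support disjoint from $K$, then $c_{\mathbb F}(\phi_H^{\pm1})\le nR^2$ for every field. The same holds with $K'$ in place of $K$.*

*Proof.* We can bound $|H_t|$ by $\sum_{i=1}^nH_i$, where $H_i=h(z_i)\prod_{j\ne i}\beta(z_j)$. Here $h\ge0$ has compact support in $\mathbb C\setminus\Gamma$, and $\beta$ is a cutoff equal to $1$ on a large disc containing $\operatorname{supp}h$. Since $\{h,\beta\}=0$, the functions $H_i$ Poisson commute.

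The support of $h$ lies in finitely many disjoint closed squares, each of area less than $R^2$. Their union has displacement energy at most $R^2$: conjugate so that the squares are far apart, and displace them simultaneously. So $\operatorname{supp}H_i$ also has displacement energy at most $R^2$. Now apply (2.1), (V1) and (V3). ∎

**Proposition 5.2.** *Let $\phi$ be as in Proposition 3.1, and write $m_{\mathbb F}=m_{\mathbb F}(\phi)$. Let $B\subset\mathbb R^{2n}$ be an open ball, let $\chi\in C_c^\infty(B,[0,1])$, and let $\varepsilon>0$. There is an integer $N\ge1$ and, for every small $\delta>0$, a Hamiltonian $G_\delta$ supported in $B$, such that for every field*
$$d_{\mathbb F}\big(\phi_{G_\delta},\ \phi_{N\delta^2m_{\mathbb F}\chi}\big)\le5\varepsilon N\delta^2 .$$
*As $\delta\to0$, the functions $G_\delta$ are bounded in $C^2$ and tend to zero in $C^1$.*

*Proof.* We work in $\delta^{-1}B$ and rescale at the end.

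**Step 1: placing copies of $\phi$.** Apply Lemma 4.1 with $m=m_0$ and with $m=m_1$, obtaining four models. Fix a Hamiltonian $H_0$ generating $\phi$. Choose the mesh $R$ so that $H_0$ and the four models are supported in the open ball of radius $R/4$. Choose an integer $I\ge\max(|m_0|,|m_1|)/\varepsilon$, and for $z\in Z$ put
$$s_z=\lfloor I\chi(\delta z)\rfloor/I\ \in\ \{0,1/I,\dots,1\}.$$
For any of the Hamiltonians $H$ just chosen, put
$$H^\delta=\sum_{z\in Z}H^{[s_z]}\circ j_z^{-1},\qquad\text{where }H^{[0]}=0 .$$
This is a finite sum of functions with disjoint supports. Let $\Phi$ be the time-one map of $H_0^\delta$.

Fix a field, and put $m=m_{\mathbb F}$ and $f=m\chi(\delta\,\cdot)$. Let $(A^\pm,E^\pm)$ be the two models belonging to $m$. By (V2), the inequalities of Lemma 4.1 hold for each rescaled copy. Multiplying them over $z$ gives
$$\phi_{(A^-)^\delta}\,\phi_{(E^-)^\delta}\preceq\Phi\preceq\phi_{(A^+)^\delta}\,\phi_{(E^+)^\delta}.\tag{5.1}$$

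**Step 2: auxiliary functions.** The periodic objects chosen in this step depend neither on $\delta$ nor on the field. This is possible because there are only four models and finitely many values of $s_z$.

Let $Y$ be the union of $K$ and all the sets $j_z\phi^t_{A^{[s]}}(L\cap\{|\cdot|\le R/4\})$. Here $z\in Z$, $t\in[0,1]$, $s\in\{0,1/I,\dots,1\}$, and $A$ comes from any of the four models. The set $Y$ is closed and periodic, and $Y\cap K'=Z$.

Choose $r\in(0,R/4)$ so that every $A^{[s]}$ is constant on the ball of radius $r$. Let $Z_r$ be the open $r$-neighbourhood of $Z$. Choose a periodic function $\rho$ with values in $[0,1]$, equal to $1$ near $Y$, such that $\operatorname{supp}\rho\cap K'\subset Z_r$.

Choose a periodic open neighbourhood $V$ of $K$ with two properties, for each model $(A,E)$. First, $E^\delta=0$ on $V$. Second, trajectories of $A^\delta$ starting in $V$ stay in the interior of $\{\rho=1\}$ for $0\le t\le1$.

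Let $C$ be a common bound for $\sup|A^\delta|+\sup|E^\delta|+\sup|f|$. Choose smooth periodic functions $U,U'\ge0$ such that

- $U=0$ near $K$, and $U\ge C$ outside $V$;
- $U'=0$ near $K'$, and $U'\ge C$ on $\operatorname{supp}\rho\setminus Z_r$.

Finally, let $\hat\chi\in C_c^\infty(B,[0,1])$ equal $1$ near $\operatorname{supp}\chi$, and put
$$u=\hat\chi(\delta\,\cdot)\,U,\qquad u'=\hat\chi(\delta\,\cdot)\,U'.$$
For small $\delta$ we have $\hat\chi(\delta\,\cdot)=1$ on the supports of $f$ and of all the functions $H^\delta$.

**Step 3: a two-sided estimate.** We claim that, for small $\delta$,
$$\phi_{u'}^{-1}\phi_f\,\phi_u^{-1}\preceq_{4\varepsilon}\Phi\preceq_{4\varepsilon}\phi_{u'}\phi_f\,\phi_u.\tag{5.2}$$
Let $(A,E)$ be either model in (5.1), and put $\widetilde A=f+\rho\,(A^\delta-f)$.

On the ball of radius $r$ about $z\in Z$ we have $A^\delta=s_z(m\pm\varepsilon)$. By the choice of $I$, it follows that $|A^\delta-f|\le3\varepsilon$ on $Z_r$ for small $\delta$. Hence $|\widetilde A-f|\le u'+3\varepsilon$ everywhere.

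The isotopy $\phi_{u'}^{\pm t}\phi_f^t$ is generated by $\pm u'+f\circ\phi_{u'}^{\mp t}$. This differs from $\pm u'+f$ by at most $\varepsilon$ for small $\delta$, because $|\nabla f|=O(\delta)$ and $|\nabla u'|=O(1)$. By (2.1),
$$\phi_{u'}^{-1}\phi_f\preceq_{4\varepsilon}\phi_{\widetilde A}\preceq_{4\varepsilon}\phi_{u'}\phi_f.\tag{5.3}$$

Next write $\phi^t_{A^\delta}\phi^t_{E^\delta}=\phi^t_{\widetilde A}\,\theta_t$. The isotopy $\theta_t$ is generated by
$$(A^\delta-\widetilde A)\circ\phi^t_{\widetilde A}+E^\delta\circ(\phi^t_{A^\delta})^{-1}\circ\phi^t_{\widetilde A}.$$
The flows of $A^\delta$ and $\widetilde A$ agree on $V$ and keep it inside $\{\rho=1\}$, so this function vanishes on $V$. It is bounded in absolute value by $C$, and it is supported where $\hat\chi(\delta\,\cdot)=1$. It therefore lies between $-u$ and $u$, so
$$\phi_u^{-1}\preceq\theta_1\preceq\phi_u .$$
Together with (5.1) and (5.3), this proves (5.2).

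**Step 4: iteration.** Put $\Psi=\phi_{u'}\Phi\,\phi_u^{-1}$. This map does not depend on the field. By (5.2),
$$\phi_f\,\phi_u^{-2}\preceq_{4\varepsilon}\Psi\preceq_{4\varepsilon}\phi_{u'}^{2}\,\phi_f .$$
Fix an integer $N\ge nR^2/\varepsilon$. Taking $N$-th powers gives
$$\Big(\prod_{j=1}^{N}\phi_f^{j}\phi_u^{-2}\phi_f^{-j}\Big)\phi_f^N\ \preceq_{4N\varepsilon}\ \Psi^N\ \preceq_{4N\varepsilon}\ \Big(\prod_{j=0}^{N-1}\phi_f^{j}\phi_{u'}^{2}\phi_f^{-j}\Big)\phi_f^N .$$
The maps $\phi_f^j$ move points by $O(N\delta)$. The functions $u$ and $u'$ vanish on fixed periodic neighbourhoods of $K$ and $K'$ respectively. So for small $\delta$, the left product is generated by a Hamiltonian supported off $K$, and the right product by one supported off $K'$. Lemma 5.1 gives
$$d_{\mathbb F}(\Psi^N,\phi_f^N)\le4N\varepsilon+nR^2\le5N\varepsilon .$$

Concatenating the flows of $-u$, $H_0^\delta$ and $u'$, and repeating $N$ times, gives a Hamiltonian $G$ generating $\Psi^N$. It is supported in $\delta^{-1}B$, and its $C^2$-norm is bounded independently of $\delta$. By (V2), $G_\delta=G^{[\delta^2]}$ has the required properties. ∎

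## 6. Floer theory on $M$

### 6.1. Quoted results

For a ring $R$, let $\Lambda^R$ be the Novikov ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in R$ and real exponents $\lambda_i\to\infty$. The valuation $\operatorname{val}$ of a series, or of a vector of series, is the least exponent that occurs. Let $\Lambda_0^R=\{\operatorname{val}\ge0\}$.

The action of a capped orbit is $\mathcal A(x)=\int H_t(x(t))\,dt-\int\bar x^*\omega$, and multiplication by $T^\lambda$ lowers action by $\lambda$. The *level* of a chain is the largest action of its terms. We use the following facts, with scalars extended to $\Lambda^R$.

- **(F1)** For a nondegenerate $H$ and a compatible $J$, there is a Floer complex $(CF(H),d)$. It is free over $\Lambda^{\mathbb Z}$ on the contractible one-periodic orbits, and is filtered by level. The PSS map is a chain homotopy equivalence to it from the Morse complex of $M$ over $\Lambda^{\mathbb Z}$. The coefficients of $d$ and of the PSS map are integer counts attached to the usual compactified moduli spaces, and vanish when these are empty. Other coefficient rings are obtained by base change.
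- **(F2)** Let $c(x,H)$ be the infimum of the levels of cycles representing the PSS image of a class $x\ne0$. It extends continuously to all $H$, depends only on $x$ and $[H]$, and satisfies
$$c(x,0)=-\operatorname{val}x,\qquad c(x,H)-c(x,H')\le\int_0^1\max(H_t-H'_t)\,dt,$$
$$c(x*y,[H][H'])\le c(x,H)+c(y,H').$$
By definition, $c^M_R([H])=c([M],H)$.
- **(F3)** Suppose every nonconstant $J$-holomorphic sphere has area greater than $\hbar$, and all Floer trajectories of energy at most $\hbar$ are regular. Then the auxiliary choices can be made so that these trajectories contribute to $d$ by their classical signed count.

For semipositive $M$ these facts are standard; see [MS2, Chapter 12] and [Oh]. For general $M$, (F1) and (F2) are established in [BX2], where the spectral invariants are treated in Theorem L. Property (F3) says that moduli spaces which are already transverse need not be perturbed. See the proof of [BX2, Theorem G] and the discussion of local Floer cohomology in [QS].

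### 6.2. Small Hamiltonians

**Lemma 6.1.** *Fix $C,r>0$ and a $C^\infty$-bounded set of families $J_{s,t}$ of compatible almost complex structures. There are $\hbar,\varepsilon_0>0$ with the following properties. No $J_{s,t}$ has a nonconstant holomorphic sphere of area at most $\hbar$. If $H:\mathbb R\times S^1\times M\to\mathbb R$ satisfies $\|H\|_{C^2}\le C$ and $\|H\|_{C^1}\le\varepsilon_0$, then for every solution of*
$$\partial_su+J_{s,t}(\partial_tu-X_H)=0,\qquad\int|\partial_su|^2\le\hbar,$$
*all the loops $u(s,\cdot)$ have diameter less than $r$.*

*Proof.* The first assertion follows from Gromov compactness. If the second fails, take a sequence of counterexamples with $\hbar,\varepsilon_0\to0$, translated so that the large loop is at $s=0$. There is too little energy for a bubble, so the gradients are uniformly bounded. A subsequence converges in $C^1_{\rm loc}$ to a holomorphic cylinder of zero energy. This limit is constant, a contradiction. ∎

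Take $r$ smaller than the convexity radius of $M$, and take $\varepsilon_0\ll\hbar$. Let $H$ be as in the lemma, independent of $s$, and generic in the sense of [FHS]. Its one-periodic orbits are short. Give them their small cappings, so that their actions are $O(\varepsilon_0)$, and let $C_0$ be their $\mathbb Z$-span.

By Lemma 6.1, a trajectory of energy at most $\hbar$ carries the small capping to the small capping. So by (F3),
$$d=d_0+d_1,\tag{6.1}$$
where $d_0:C_0\to C_0$ is the classical count of these trajectories, and the entries of $d_1$ have valuation at least $\hbar/2$.

The complex $(C_0,d_0)$ is the classical local Floer complex, and its homology is $H_*(M;\mathbb Z)$ [Fl]. Indeed, Lemma 6.1 also applies to continuation maps and to their homotopies. Counting low-energy solutions therefore identifies this complex, up to homotopy, with that of a $C^2$-small autonomous Morse function. This classical statement also holds for a time-dependent $J_t$.

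**Lemma 6.2.** *Let $B$ be a ball about the origin whose closure lies in a Darboux chart of $M$. For each $C$ there is $\varepsilon_1>0$ such that, for every field,*
$$c^M_{\mathbb F}([H])\le c_{\mathbb F}(\phi_H)$$
*whenever $H$ is supported in $B$, $\|H\|_{C^2}\le C$ and $\|H\|_{C^1}\le\varepsilon_1$.*

*Proof.* Take $J$ standard near $\overline B$. Let $f$ be a Morse function on $M$ that equals $-|z|^2$ near $\overline B$ and is smaller outside $\overline B$ than on $\partial B$. For small $\eta>0$, let $H'$ be a small generic perturbation of $H+\eta f$, unchanged near $\partial B$. If $\varepsilon_1$ is small, then (6.1) applies to $H'$.

Call an orbit *inner* or *outer* according as it lies inside or outside $B$. The outer orbits have action less than $h=H'|_{\partial B}<0$.

We claim that a trajectory $u$ counted by $d_0$ and ending at an inner orbit stays in $B$. This is the integrated maximum principle of [AS]. Suppose it fails. Shrink $B$ slightly so that $\partial B$ is transverse to $u$, and put $\Sigma=u^{-1}(M\setminus B)$. Let $x$ be the initial orbit of $u$. The number $\iota=\int_{\partial\Sigma}dt$ is $1$ if $x$ is outer and $0$ otherwise. Let $\lambda=\frac12\omega(z,\cdot)$ on the chart. Since $u$ respects the small cappings, Stokes' theorem gives
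$$0<\int_\Sigma|\partial_su|^2=\int_{\partial\Sigma}\lambda(du-X_{H'}\,dt)+\iota\,\big(\lambda(X_{H'})|_{\partial B}+\mathcal A(x)-h\big).$$
The first term is nonpositive, by Floer's equation and because $|z|\circ u$ increases into $\Sigma$. The second is nonpositive because $\lambda(X_{H'})=-\eta|z|^2$ on $\partial B$. This contradiction proves the claim.

The same argument confines the trajectories in $\mathbb R^{2n}$, where $H'$ is extended by $-\eta|z|^2$. So the outer orbits span a subcomplex of $C_0$, and the quotient is the Floer complex appearing in (V4).

Lemma 6.1 also applies to the capped cylinders that define the PSS image of $[M]$. So that image is a cycle $x_0+x_1$, with $x_0\in C_0\otimes\mathbb F$ and $\operatorname{val}x_1\ge\hbar/2$. In particular $d_0x_0=0$.

By (V4), there is $y\in C_0\otimes\mathbb F$ such that the inner part of $x_0+d_0y$ has level at most $c_{\mathbb F}(\phi_H)+o(1)$ as $H'\to H$. Its outer part has negative level, and so does $x_1+d_1y$. Since $c_{\mathbb F}(\phi_H)\ge0$, the cycle $x_0+x_1+dy$ has level at most $c_{\mathbb F}(\phi_H)+o(1)$. Let $H'\to H$. ∎

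### 6.3. Loops

Let $\vartheta$ be the order of the torsion subgroup of $H_*(M;\mathbb Z)$. Call a field *good* if $\vartheta$ is invertible in it. The next proof is modelled on the invertibility of Seidel's elements [Se], but uses only (F1)–(F3).

**Proposition 6.3.** *If $g\in\widehat{\mathcal H}$ has time-one map the identity, and $\mathbb F,\mathbb F'$ are good fields, then*
$$c^M_{\mathbb F}(g)+c^M_{\mathbb F'}(g^{-1})\ge0 .$$

*Proof.* Write $g=[G]$, with $G$ periodic in time. Let $f$ be a generic time-dependent Hamiltonian, so $C^2$-small that its orbits, with their small cappings, have actions in $[-\varepsilon,\varepsilon]$. Let $H=G+f\circ(\phi_G^t)^{-1}$, so that $[H]=g[f]$.

The substitution $u(s,t)=\phi_G^t(v(s,t))$ identifies the orbits and smooth trajectories of $(H,J)$ with those of $(f,(\phi_G^t)^*J)$. It preserves energies and linearized operators, and hence the classical signs. The orbits of $H$ are all freely homotopic to each other. They are contractible, because Floer homology is nonzero.

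Choose a basis of $CF(H)$ by multiplying each capped orbit by a power of $T$, so that its level equals the action of the corresponding orbit of $f$. Then the level of any chain differs from minus its valuation by at most $\varepsilon$. Apply Lemma 6.1 to $(f,(\phi_G^t)^*J)$ and (F3) to $(H,J)$. In this basis, the differential of $CF(H)$ has the form (6.1), and $H_*(C_0,d_0)\cong H_*(M;\mathbb Z)$.

Put $R=\mathbb Z[1/\vartheta]$. Then $H_*(M;R)$ is free, of some rank $b>0$. So
$$C_0\otimes R=W\oplus W_1\oplus W_2,$$
where $W\cong R^b$, and $d_0$ maps $W_1$ isomorphically onto $W_2$ and vanishes on $W\oplus W_2$.

Extend scalars to $\Lambda_0^R$. Since $d_1$ has positive valuation, $W_1\oplus dW_1$ is a contractible subcomplex, and $W$ is a complementary submodule. So the complex is homotopy equivalent over $\Lambda_0^R$ to a free complex of rank $b$. The differential of that complex vanishes, because Floer homology over $\Lambda^{\mathbb Q}$ has dimension $b$.

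The PSS map thus gives a matrix $P\in GL_b(\Lambda^R)$. Homotopy equivalences over $\Lambda_0^R$ do not decrease valuations, and they survive base change. So for each good field $\mathbb F$, the image $P_{\mathbb F}$ of $P$ satisfies
$$|c(x,H)+\operatorname{val}(P_{\mathbb F}x)|\le\varepsilon\qquad\text{for all }x\ne0 .$$
By (F2),
$$-c^M_{\mathbb F}([H]^{-1})\le c(x,H)+\operatorname{val}x\le c^M_{\mathbb F}([H]).$$
These inequalities bound from below the valuations of the entries of $P_{\mathbb F}$, and likewise of $P_{\mathbb F'}^{-1}$. Taking determinants gives
$$-\operatorname{val}\det P_{\mathbb F}\le b\big(c^M_{\mathbb F}([H])+\varepsilon\big),\qquad\operatorname{val}\det P_{\mathbb F'}\le b\big(c^M_{\mathbb F'}([H]^{-1})+\varepsilon\big).$$

Now $\det P$ is a unit of $\Lambda^R$, so its leading coefficient is a unit of $R$. Its valuation is therefore the same over all good fields. Adding the two inequalities gives $c^M_{\mathbb F}([H])+c^M_{\mathbb F'}([H]^{-1})\ge-2\varepsilon$. Let $f$ and $\varepsilon$ tend to zero. ∎

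This yields a lower bound that holds in all homotopy classes at once.

**Corollary 6.4.** *If $g\in\widehat{\mathcal H}$ has time-one map $\phi$, and $\mathbb F,\mathbb F'$ are good fields, then*
$$\|\phi\|\ge\gamma_{\mathbb Z}(\phi)\ge-c^M_{\mathbb F}(g)-c^M_{\mathbb F'}(g^{-1}).$$

*Proof.* Let $h$ be any element with time-one map $\phi$. By Proposition 6.3 and the triangle inequality,
$$0\le c^M_{\mathbb F}(gh^{-1})+c^M_{\mathbb F'}(hg^{-1})\le c^M_{\mathbb F}(g)+c^M_{\mathbb F'}(g^{-1})+c^M_{\mathbb F}(h^{-1})+c^M_{\mathbb F'}(h).$$
Base change does not raise levels, so the last two terms sum to at most $c^M_{\mathbb Z}(h^{-1})+c^M_{\mathbb Z}(h)$. By (F2), this is at most the Hofer length of any Hamiltonian representing $h$. Take the infimum over $h$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Fix a prime $\ell$. Let $\mathcal P$ be the set of pairs $(g_0,g_1)\in\widehat{\mathcal H}^2$ with the following property: for each $\varepsilon>0$, some $g$ is $\varepsilon$-close to $g_1$ over all fields of characteristic $\ell$, and $\varepsilon$-close to $g_0$ over all other fields. By bi-invariance, $\mathcal P$ is a subgroup. It contains the diagonal, and it is closed for the pseudometric $D=\sup_{\mathbb F}d^M_{\mathbb F}$.

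Let $B$ be a Darboux ball as in Lemma 6.2, and let $\chi\in C_c^\infty(B,[0,1])$. Take $G_\delta$ from Proposition 5.2. For small $\delta$, Lemma 6.2 applies to the concatenated Hamiltonians representing $[G_\delta][N\delta^2m_{\mathbb F}\chi]^{-1}$ and its inverse. Hence, for every field,
$$d^M_{\mathbb F}\big([G_\delta],[N\delta^2m_{\mathbb F}\chi]\big)\le5\varepsilon N\delta^2 .$$
Choose a small $\delta$ such that $j=1/(N\delta^2)$ is an integer. Bi-invariance gives
$$d^M_{\mathbb F}\big([G_\delta]^j,[m_{\mathbb F}\chi]\big)\le5\varepsilon .$$
So $([m_0\chi],[m_1\chi])\in\mathcal P$.

It follows that the $D$-closed subgroup $\mathcal N=\{g:([0],g)\in\mathcal P\}$ contains $[(m_1-m_0)\chi]$ for every such $\chi$. Since $m_1\ne m_0$, scaling $\chi$ and taking powers shows that $\mathcal N$ contains $[t\chi]$ for all $t\in\mathbb R$.

For autonomous $F$ and $F'$, (F2) gives $D([F/j][F'/j],[(F+F')/j])=O(j^{-2})$. The $j$-th powers of these elements are therefore $O(1/j)$ apart. Thus the functions $F$ such that $[tF]\in\mathcal N$ for all $t$ form a vector space. By a partition of unity, it is all of $C^\infty(M)$.

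For a time-dependent $H$, the same estimate shows that $[H]$ is within $O(1/j)$ of the ordered product of the elements $[H_{i/j}/j]$, $1\le i\le j$. So $\mathcal N=\widehat{\mathcal H}$.

Finally, for each $i\ge1$ choose $h_i$ that is $\varepsilon/k$-close to $g_0^{-1}g_i$ in characteristic $\ell_i$, and $\varepsilon/k$-close to $[0]$ in all other characteristics. Then $g=g_0h_1\cdots h_k$ is as required. ∎

**Proof of Theorem A.** Choose distinct primes $\ell_1,\dots,\ell_k$ not dividing $\vartheta$, and put $\varepsilon=1/(4k)$. By Theorem B, there are elements $h_i$ that are $\varepsilon$-close to the constant Hamiltonian $[1]$ in characteristic $\ell_i$, and $\varepsilon$-close to $[0]$ in all other characteristics. Let $\psi_i$ be the time-one map of $h_i$, and put $h^v=h_1^{v_1}\cdots h_k^{v_k}$.

The element $g=h^v(h^w)^{-1}$ is a product of conjugates of the elements $h_i^{v_i-w_i}$. This gives the upper bound, with $C=\sum_i\|\psi_i\|$. Since constants are central, it also gives
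$$d^M_{\mathbb F_{\ell_i}}\big(g,[v_i-w_i]\big)\le\tfrac14|v-w|_\infty,\qquad d^M_{\mathbb Q}\big(g,[0]\big)\le\tfrac14|v-w|_\infty .$$
After exchanging $v$ and $w$ if necessary, choose $i$ with $w_i-v_i=|v-w|_\infty$. Then
$$c^M_{\mathbb F_{\ell_i}}(g)+c^M_{\mathbb Q}(g^{-1})\le-\tfrac12|v-w|_\infty ,$$
and Corollary 6.4 gives the lower bound. ∎

**Proof of Corollary C.** (a) Fix a prime $\ell\nmid\vartheta$. By Theorem B, choose $g_j$ that is $1/j$-close to the constant $[-j]$ in characteristic $\ell$, and $1/j$-close to $[0]$ in all other characteristics. Its time-one map has $\gamma_{\mathbb F}\le2/j$ for every field. By Corollary 6.4, its Hofer norm is at least $j-2/j$.

(b) On $\mathbb{CP}^n$ every field is good, and $c^M_{\mathbb F}(g)+c^M_{\mathbb F}(g^{-1})$ is bounded [EP1, KS]. So $c^M_{\mathbb F}$ is a quasimorphism. Let $\mu_{\mathbb F}$ be its homogenization, and put $\nu_\ell=\mu_{\mathbb F_\ell}-\mu_{\mathbb Q}$.

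Apply Proposition 6.3 to the positive and negative powers of a loop. This shows that $\nu_\ell$ vanishes on the kernel of $\widehat{\mathcal H}\to\mathrm{Ham}(\mathbb{CP}^n)$. That kernel is central, so $\nu_\ell$ descends to $\mathrm{Ham}(\mathbb{CP}^n)$. It is Hofer–Lipschitz by (F2).

For the elements $h_j$ in the proof of Theorem A, each entry of the $k\times k$ matrix $(\nu_{\ell_i}(h_j))$ is within $1/(2k)$ of the corresponding entry of the identity matrix. So this matrix is invertible, and the $\nu_\ell$ are linearly independent. ∎
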